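\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wh}{\widehat}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Pb}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Ellipsoids and higher order potentials]{Characterization of ellipsoids by the potentials of anisotropic elliptic operators of higher order}
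\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ellipsoids are the only bounded bodies whose Newtonian potential is quadratic inside the body. We prove the corresponding statement for every homogeneous strongly elliptic operator or system of order $2m\geq 4$ with constant coefficients, in every dimension $n\geq2$: a measurable set of finite positive measure on which the volume potential is a polynomial of degree at most $2m$ is an ellipsoid. No symmetry of the operator is assumed, and no convexity or regularity of the set. We deduce the converse of Newton's shell theorem for these operators, Eshelby's characterization of inclusions with uniform fields in scalar media of higher order, and the equality case of the Hashin--Shtrikman bound for their polarization tensors. The proof replaces the maximum principle by an energy identity which determines all moments of the set from those of order at most two.
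\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $n\geq 2$, $m\geq 2$ and $N\geq1$. We consider the operator
\begin{equation}\label{operator}
P(D)=\sum_{|\alpha|=2m}P_\alpha D^\alpha,\qquad D=-\I\nabla,
\end{equation}
in $\Rn$, where the $P_\alpha$ are constant complex $N\times N$ matrices. We assume that it is strongly elliptic:
\begin{equation}\label{elliptic}
\re\langle P(\xi)z,z\rangle>0\qquad\text{for all }\xi\in\Rn\setminus\{0\},\ z\in\C^N\setminus\{0\}.
\end{equation}
Up to a sign, every scalar homogeneous elliptic operator with real coefficients satisfies \eqref{elliptic}.

Fix $f\in\C^N\setminus\{0\}$; in the scalar case take $f=1$. Let $A\subset\Rn$ be measurable, with measure $0<|A|<\infty$ and characteristic function $\chi_A$. A \emph{potential} of $A$ is a function $u\in H^{2m}_{\mathrm{loc}}(\Rn;\C^N)$ such that
\begin{equation}\label{potential}
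P(D)u=f\chi_A\quad\text{in }\Rn,\qquad \nabla^{2m}u\in L^2(\Rn).
\end{equation}
Potentials exist, and any two of them differ by a polynomial of degree at most $2m-1$; see Section~\ref{sec_potentials}. We say that $A$ \emph{is an ellipsoid} if it differs by a null set from the image of the unit ball under an invertible affine map.

\begin{theorem}\label{main}
Let $P(D)$ be as in \eqref{operator} and \eqref{elliptic}, with $m\geq2$. Let $A\subset\Rn$ be measurable with $0<|A|<\infty$, and let $u$ be a potential of $A$. Then $u$ coincides almost everywhere on $A$ with a polynomial of degree at most $2m$ if and only if $A$ is an ellipsoid.
\end{theorem}

The first part of the following corollary is Newton's theorem on homothetic shells, together with its converse. The second part classifies the contact sets of finite positive measure in the associated free boundary problem, with no sign condition on the solution.

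\begin{corollary}\label{cor}
Let $P(D)$ be as in Theorem~\ref{main}.
\begin{enumerate}[\rm(i)]
\item Let $\Omega$ be a bounded connected open set with $0\in\Omega\subset t\Omega$ for some $t>1$. The potentials of the shell $t\Omega\setminus\Omega$ are polynomials of degree at most $2m-1$ in the cavity $\Omega$ if and only if $\Omega$ is an ellipsoid.
\item Let $0<|A|<\infty$. If there is $w\in H^{2m}_{\mathrm{loc}}(\Rn;\C^N)$ such that, almost everywhere,
\[
w=0\ \text{ on }A,\qquad P(D)w=f\ \text{ on }\Rn\setminus A,\qquad |w(x)|\leq C(1+|x|)^{2m},
\]
then $A$ is an ellipsoid.
\end{enumerate}
\end{corollary}

Our second theorem concerns inclusions. Let $S^m$ be the space of real symmetric $m$-tensors on $\Rn$ with its standard inner product. We identify $\sigma\in S^m$ with the form $\sigma(\xi)=\langle\sigma,\xi^{\otimes m}\rangle$. Let $a$ and $b$ be symmetric positive definite operators on $S^m$ such that $b-a$ is invertible. A bounded connected open set $\Omega$ with moduli $b$ is placed in a medium with moduli $a$. Put $c=a+(b-a)\chi_\Omega$, and let $\Gc$ be the closure of $\{\nabla^m\phi:\phi\in C_c^\infty(\Rn;\R)\}$ in $L^2(\Rn;S^m)$. By the Lax--Milgram lemma, each load $\tau\in S^m$ produces a unique field $e_\tau$ with
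\begin{equation}\label{transmission}
e_\tau-\tau\in\Gc,\qquad c\,e_\tau-a\tau\in\Gc^\perp .
\end{equation}
This is the weak form of the equation $\operatorname{div}^m(c\nabla^m U)=0$, with $e_\tau=\nabla^mU$ tending to $\tau$ at infinity. The polarization and the polarization tensor are
\[
p_\tau=(b-a)e_\tau\chi_\Omega,\qquad \Pb\tau=\int_\Omega p_\tau\dd x .
\]

\begin{theorem}\label{inclusion}
Let $m\geq2$, and let $a$, $b$ and $\Omega$ be as above.
\begin{enumerate}[\rm(i)]
\item The field $e_\tau$ is constant in $\Omega$ for every $\tau\in S^m$ if and only if $\Omega$ is an ellipsoid.
\item If $b-a$ is positive definite, then
\begin{equation}\label{HS}
|\Omega|\tr(a\,\Pb^{-1})\leq \tr\big(a(b-a)^{-1}\big)+1,
\end{equation}
with equality if and only if $\Omega$ is an ellipsoid.
\item Suppose that for a single load $\tau$ the polarization $p_\tau$ is equal in $\Omega$ to a constant tensor $\sigma\neq0$, and that the form $\sigma(\xi)$ has a nonnegative factor of degree at least four. Then $\Omega$ is an ellipsoid.
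\end{enumerate}
\end{theorem}

For even $m\geq4$, part (iii) applies to every nonzero semidefinite form $\sigma$. In contrast, for $m=1$ and $n=3$ there are inclusions other than ellipsoids with a uniform field for one load \cite{Liu}. The inequality \eqref{HS} follows from the classical argument of Hashin and Shtrikman \cite{HS}; see \cite{Lipton,CV} for $m=1$. What is new in (ii) is the case of equality. The reduction of this case to uniformity of the fields follows Kang and Milton \cite{KM}.

The main tool is the second order operator
\[
\Bc=X(X+n)-\sum_{j,k}M_{jk}\partial_j\partial_k,\qquad X=x\cdot\nabla,
\]
where the origin is the centroid of $A$ and $M$ is a multiple of its covariance matrix. The equation $\Bc\chi_A=0$ is a recursion for the moments of $A$, and it holds only for an ellipsoid. Since $\Bc$ is built from translations and dilations, it can be moved past any homogeneous Fourier multiplier. This allows us to compute a positive energy of the distribution $\Bc\chi_A$ from the values of the potential on $A$. If the potential is a polynomial there, the result involves only moments of $\Bc\chi_A$ of order at most two, and these vanish by the choice of the origin and of $M$. The symbol $P(\xi)$ enters only through its homogeneity and through \eqref{elliptic}.

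We turn to earlier work. For the Laplacian in three dimensions, the converse of Newton's theorem is due to Dive \cite{Dive} and Nikliborc \cite{Nik}. Higher dimensions were treated by DiBenedetto and Friedman \cite{DF} and by Friedman and Sakai \cite{FS}. Unbounded sets were classified by Sakai \cite{Sakai} in the plane and by Eberle, Figalli and Weiss \cite{EFW} in general. We refer to \cite{KL} for a survey. Eshelby \cite{Esh57,Esh61} showed that ellipsoidal elastic inclusions are uniformly strained, and conjectured that no other inclusion has this property. Kang and Milton \cite{KM} and Liu \cite{Liu} proved the weak form of this conjecture in isotropic media by reducing it to the Newtonian potential. Yuan, Huang and Wang \cite{YHW} treated some anisotropic media for which such a reduction is available. For the strong form, which involves a single load, see \cite{ACKLMZ,Mor}. Mortazavi \cite{Mor}, building on work of Song, also argues with measurable sets and their second moments. Our use of Lemma~\ref{level}, and of the antisymmetry in Lemma~\ref{cubic}, has a counterpart in his paper.

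A scalar operator \eqref{operator} reduces to the Laplacian when $n=2$, or when its symbol has a real quadratic factor. For $n\geq3$ a general symbol is irreducible, and there is no maximum principle with which to compare $A$ with an ellipsoid. To our knowledge, no converse of Newton's theorem was known for such operators. Ellipsoids are known to support the minimizers of many anisotropic interaction energies \cite{CS,MMRSV,FMMRSV}. Uniqueness in those results rests on an inequality for the potential outside the support, which is not part of our hypotheses.

Two cases are not settled here: sets of infinite measure, and systems of order two, such as classical anisotropic elasticity. Remark~\ref{rem_order} shows where the assumption $m\geq2$ is used.

Section~\ref{sec_prelim} constructs the potentials and describes the operator $\Bc$. Section~\ref{sec_determination} contains the energy identity and the proofs of Theorem~\ref{main} and Corollary~\ref{cor}. Theorem~\ref{inclusion} is proved in Section~\ref{sec_inclusions}. The fact that ellipsoids do have polynomial potentials is classical, and Appendix~\ref{appendix} gives a short proof of it.

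\section{Preliminaries}\label{sec_prelim}

We write $\wh\phi(\xi)=\Fc\phi(\xi)=\int e^{-\I x\cdot\xi}\phi(x)\dd x$ and $\chi=\chi_A$. When $X$ acts on a function of $\xi$, it denotes $\xi\cdot\nabla_\xi$. Thus
\begin{equation}\label{euler}
\Fc(X\phi)=-(X+n)\wh\phi .
\end{equation}
We fix $\theta\in C_c^\infty(\Rn)$ with $0\leq\theta\leq1$ and $\theta=1$ near the origin.

\subsection{Potentials}\label{sec_potentials}

The following standard fact is obtained by iterating \cite[Lemma 7.7]{GT}.

\begin{lemma}\label{level}
If $w\in H^k_{\mathrm{loc}}(\Rn)$ vanishes almost everywhere on a measurable set, then so do its derivatives of order at most $k$.
\end{lemma}

Let $0<|A|<\infty$ and let $k\geq2$ be an integer. Let $\kappa$ be a smooth scalar or vector valued function on $\Rn\setminus\{0\}$, positively homogeneous of degree $-k$. Define $V_\kappa=V_\kappa^0+V_\kappa^\infty$ by
\begin{equation}\label{V}
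V_\kappa^0(x)=\frac1{(2\pi)^n}\int\Big(e^{\I x\cdot\xi}-\sum_{j=0}^{k-2}\frac{(\I x\cdot\xi)^j}{j!}\Big)\theta\kappa\wh\chi\dd\xi,
\qquad V_\kappa^\infty=\Fc^{-1}\big((1-\theta)\kappa\wh\chi\big).
\end{equation}

\begin{lemma}\label{lem_V}
The function $V^0_\kappa$ is smooth and $O(|x|^{k-1})$, and $V_\kappa^\infty\in H^k(\Rn)$. We have
\begin{equation}\label{DV}
D^\alpha V_\kappa=\Fc^{-1}(\xi^\alpha\kappa\wh\chi)\qquad\text{for }|\alpha|\in\{k-1,k\}.
\end{equation}
These derivatives belong to $L^\infty(\Rn)$ if $|\alpha|=k-1$, and to $L^2(\Rn)$ if $|\alpha|=k$.
\end{lemma}

\begin{proof}
The function $\wh\chi$ is bounded and square integrable, so $V_\kappa^\infty\in H^k(\Rn)$. An $x$-derivative of order $l$ of the bracket in \eqref{V} is bounded by $|x|^{k-1-l}|\xi|^{k-1}$ if $l\leq k-1$, and by $|\xi|^l$ if $l\geq k-1$. Since $n\geq2$, the function $|\xi|^{-1}$ is locally integrable. We may therefore differentiate under the integral sign. This gives the assertions about $V^0_\kappa$ and formula \eqref{DV}. The $L^2$ bound follows from Plancherel's theorem.

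Let $|\alpha|=k-1$. Then $D^\alpha V^0_\kappa$ is bounded, since its Fourier transform is integrable. The symbols $(1-\theta)\xi^\alpha\kappa$ and $(1-\theta)\xi_j\xi^\alpha\kappa$ have derivatives of every order $l$ bounded by $C_l|\xi|^{-l}$. By Mikhlin's theorem \cite[Chapter IV]{Stein} they are multipliers on $L^p$ for $1<p<\infty$. Taking $p>n$, we obtain $D^\alpha V_\kappa^\infty\in W^{1,p}(\Rn)\subset L^\infty(\Rn)$.
\end{proof}

With $k=2m$ and $\kappa=P(\xi)^{-1}f$, the function $V_\kappa$ is a potential of $A$. Conversely, let $u$ be any potential. Applying $D^\alpha$ to \eqref{potential} and taking the Fourier transform gives
\begin{equation}\label{Du}
D^\alpha u=\Fc^{-1}\big(\xi^\alpha P(\xi)^{-1}f\,\wh\chi\big),\qquad|\alpha|=2m .
\end{equation}
Hence $u$ is unique up to a polynomial of degree at most $2m-1$.

\subsection{An equation for the moments}\label{sec_moments}

In this subsection $A$ is bounded, $|A|>0$, and $\int_Ax\dd x=0$. Put
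\begin{equation}\label{B}
M_{jk}=\frac{n+2}{|A|}\int_Ax_jx_k\dd x,\qquad \Delta_M=\sum_{j,k}M_{jk}\partial_j\partial_k,\qquad \Bc=X(X+n)-\Delta_M .
\end{equation}
The matrix $M$ is positive definite. Define the real analytic function
\begin{equation}\label{G}
G(\xi)=\int_A\Bc_x e^{-\I x\cdot\xi}\dd x=\big(X(X+n)+M\xi\cdot\xi\big)\wh\chi(\xi).
\end{equation}
It satisfies $G(-\xi)=\overline{G(\xi)}$.

\begin{lemma}\label{low}
We have $\int_A\Bc p\dd x=0$ for every polynomial $p$ of degree at most two. Moreover, $G(\xi)=O(|\xi|^3)$ as $\xi\to0$, and $|\xi|^{-2}G$ is square integrable on $\{|\xi|>1\}$.
\end{lemma}

\begin{proof}
We compute
\[
\Bc1=0,\qquad \Bc x_j=(n+1)x_j,\qquad \Bc(x_jx_k)=2(n+2)x_jx_k-2M_{jk}.
\]
Each of these functions has integral zero over $A$. Expanding the exponential in \eqref{G} now gives $G=O(|\xi|^3)$. Since $A$ is bounded, all derivatives of $\wh\chi$ belong to $L^2(\Rn)$. The operator in \eqref{G} has coefficients of degree at most two, and the last assertion follows.
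\end{proof}

\begin{lemma}\label{bessel}
If $G\equiv0$, then $A$ differs by a null set from $E=\{x:M^{-1}x\cdot x<1\}$.
\end{lemma}

\begin{proof}
The substitution $x=M^{1/2}y$ takes $E$ to the unit ball $B$ and $\Bc$ to $X(X+n)-\Delta$. Since $(X+n)\psi=\operatorname{div}(y\psi)$, for every smooth $\phi$ we have
\begin{equation}\label{ball}
\int_B(X+n)X\phi\dd y=\int_{\Sn}\partial_r\phi\dd S=\int_B\Delta\phi\dd y .
\end{equation}
Thus $\int_E\Bc\phi\dd x=0$. It follows that both $F=\wh\chi_E/|E|$ and $F=\wh\chi_A/|A|$ satisfy
\[
\big(X(X+n)+M\xi\cdot\xi\big)F=0,\qquad F(0)=1 .
\]
Both are entire functions. If $F_l$ denotes the homogeneous part of degree $l$ in the Taylor series of $F$, and $F_{-1}=0$, then
\[
F_0=1,\qquad l(l+n)F_l=-(M\xi\cdot\xi)F_{l-2}\quad\text{for }l\geq1 .
\]
These relations determine $F$. Hence $\chi_A/|A|=\chi_E/|E|$ almost everywhere.
\end{proof}

\section{Determination of the set}\label{sec_determination}

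Throughout this section, $\kappa\in C^\infty(\Rn\setminus\{0\};\C)$ satisfies
\begin{equation}\label{kappa}
\kappa(t\xi)=t^{-4}\kappa(\xi)\ \text{ for all real }t\neq0,\qquad \re\kappa\geq0,\qquad\re\kappa\not\equiv0 .
\end{equation}
In particular, $\kappa$ is even and $\re\kappa>0$ on a nonempty open cone. Both main theorems will follow from the next result.

\begin{theorem}\label{multiplier}
Let $0<|A|<\infty$, let $\kappa$ satisfy \eqref{kappa}, and let $v\in H^4_{\mathrm{loc}}(\Rn)$ satisfy
\begin{equation}\label{v}
D^\alpha v=\Fc^{-1}(\xi^\alpha\kappa\wh\chi_A)\qquad\text{for all }|\alpha|=4 .
\end{equation}
If $v$ coincides almost everywhere on $A$ with a polynomial of degree at most four, then $A$ is an ellipsoid.
\end{theorem}

\subsection{Integral identities}

In this subsection $A$ is bounded with centroid at the origin, and $M$, $\Bc$ and $G$ are as in Section~\ref{sec_moments}. Let $V=V_\kappa$ be given by \eqref{V} with $k=4$. Nothing is assumed here about the values of $V$ on $A$.

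\begin{lemma}\label{cubic}
If $|\alpha|=3$, then $\int_AD^\alpha V\dd x=0$.
\end{lemma}

\begin{proof}
The function $\xi^\alpha\kappa\wh\chi$ belongs to $L^1+L^2$, and $\chi\in L^1\cap L^2$. By \eqref{DV} and Parseval's formula,
\[
\int_AD^\alpha V\dd x=\frac1{(2\pi)^n}\int\xi^\alpha\kappa(\xi)|\wh\chi(\xi)|^2\dd\xi .
\]
The integrand is integrable. It is also odd, because $\kappa$ and $|\wh\chi|^2$ are even.
\end{proof}

Moving $\Bc$ past a multiplier of degree $-4$ replaces $X$ by $X-4$. We therefore introduce
\[
\Bc'=(X-4)(X+n-4)-\Delta_M .
\]

\begin{proposition}\label{energy}
We have
\begin{equation}\label{energy_eq}
\int_A\Bc\Bc'V\dd x=\frac1{(2\pi)^n}\int_{\Rn}\kappa(\xi)|G(\xi)|^2\dd\xi ,
\end{equation}
and the integral on the right converges absolutely.
\end{proposition}

\begin{proof}
The functional $\Lambda(\phi)=\int_A\Bc\Bc'\phi\dd x$ is continuous on $H^4_{\mathrm{loc}}(\Rn)$. Since $\Bc'$ does not raise the degree of a polynomial, Lemma~\ref{low} shows that $\Lambda$ vanishes on polynomials of degree at most two.

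For $R>1$ put
\[
\eta_R(\xi)=\theta(\xi/R)-\theta(R\xi),\qquad V_R=\Fc^{-1}(\eta_R\kappa\wh\chi).
\]
The function $\eta_R$ has compact support in $\Rn\setminus\{0\}$, so $V_R$ is a Schwartz function. If we insert the factor $\eta_R$ into both terms of \eqref{V}, we obtain $V_R-q_R$, where $q_R$ is a polynomial of degree at most two. We have $|\eta_R|\leq1$, and $\eta_R\to1$ pointwise away from the origin. The bounds in the proof of Lemma~\ref{lem_V} and dominated convergence give $V_R-q_R\to V$ in $H^4_{\mathrm{loc}}(\Rn)$. Consequently
\begin{equation}\label{limit}
\Lambda(V)=\lim_{R\to\infty}\Lambda(V_R).
\end{equation}

By the homogeneity of $\kappa$, we have $(X+4)(\kappa g)=\kappa Xg$ for smooth $g$. Together with \eqref{euler} this gives
\begin{align*}
\Fc(\Bc'V_R)&=\big((X+n+4)(X+4)+M\xi\cdot\xi\big)(\kappa\eta_R\wh\chi)\\
&=\kappa\,\big(X(X+n)+M\xi\cdot\xi\big)(\eta_R\wh\chi)=\kappa\,(\eta_RG+r_R),
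\end{align*}
where
\[
r_R=2(X\eta_R)X\wh\chi+\big(X(X+n)\eta_R\big)\wh\chi .
\]
For a Schwartz function $\psi$, the inversion formula and \eqref{G} give $\int_A\Bc\psi\dd x=(2\pi)^{-n}\int\wh\psi\,\overline G\dd\xi$. Hence
\begin{equation}\label{truncated}
\Lambda(V_R)=\frac1{(2\pi)^n}\int\kappa\,(\eta_RG+r_R)\,\overline G\dd\xi .
\end{equation}

The operator $X$ commutes with dilations, so $X\eta_R$ and $X^2\eta_R$ are bounded uniformly in $R$. At each fixed $\xi\neq0$ they vanish for large $R$. The integrand in \eqref{truncated} therefore tends pointwise to $\kappa|G|^2$, and it is dominated by
\[
C|\xi|^{-4}|G|\big(|G|+|X\wh\chi|+|\wh\chi|\big).
\]
By Lemma~\ref{low}, this function is $O(|\xi|^{-1})$ near the origin. On $\{|\xi|>1\}$ it is a constant times the product of $|\xi|^{-2}|G|$ and $|\xi|^{-2}(|G|+|X\wh\chi|+|\wh\chi|)$, and both factors are square integrable. It is thus integrable on $\Rn$. Letting $R\to\infty$ in \eqref{truncated} and using \eqref{limit} proves \eqref{energy_eq}.
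\end{proof}

\begin{remark}\label{rem_order}
The function $G$ is the Fourier transform of $\Bc\chi_A$, a distribution which belongs to $H^{-2}(\Rn)$. The weight $|\xi|^{-4}$ makes its energy finite. For an operator of order two the weight would be $|\xi|^{-2}$, and the integral in \eqref{energy_eq} could diverge even when $\partial A$ is smooth. This is the reason for the assumption $m\geq2$.
\end{remark}

\subsection{Proof of Theorem~\ref{multiplier}}

By \eqref{DV} and \eqref{v}, the difference $v-V_\kappa$ is a polynomial of degree at most three. The hypothesis thus says that $V=V_\kappa$ coincides almost everywhere on $A$ with a polynomial $q$ of degree at most four. By Lemma~\ref{level},
\begin{equation}\label{jets}
\partial^\alpha V=\partial^\alpha q\quad\text{almost everywhere on }A,\qquad|\alpha|\leq4 .
\end{equation}

We first show that $A$ is bounded up to a null set. The derivatives $\partial_j\partial_k\Delta q$ are constants. Integrating \eqref{jets} over $A$ and using \eqref{DV}, we find for $y\in\Rn\setminus\{0\}$ that
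\[
|A|\,\re\,(y\cdot\nabla)^2\Delta q=\frac1{(2\pi)^n}\int(y\cdot\xi)^2|\xi|^2\re\kappa(\xi)\,|\wh\chi(\xi)|^2\dd\xi>0 .
\]
The inequality is strict because $\re\kappa>0$ on an open cone, while $\wh\chi$ is continuous and $\wh\chi(0)=|A|$. Hence $x\mapsto\re\nabla\Delta q(x)$ is an invertible affine map of $\Rn$. By \eqref{jets} and Lemma~\ref{lem_V}, this map is essentially bounded on $A$. After removing a null set, we may therefore assume that $A$ is bounded.

The hypotheses of the theorem are preserved when $A$ and $v$ are translated together. We may thus assume that the centroid of $A$ is the origin, and that $V$ and $q$ in \eqref{jets} refer to this position. Write $q=q_0+\dots+q_4$, with $q_l$ homogeneous of degree $l$. For $|\alpha|=3$, the function $\partial^\alpha q_4$ is linear and so has integral zero over $A$. Lemma~\ref{cubic} and \eqref{jets} give
\[
0=\int_A\partial^\alpha V\dd x=\int_A\partial^\alpha q\dd x=|A|\,\partial^\alpha q_3 .
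\]
Thus $q_3=0$. Since $(X-4)q_4=0$, we obtain
\[
\Bc'q=-\Delta_Mq_4+\Bc'(q_0+q_1+q_2),
\]
which is a polynomial of degree at most two. Proposition~\ref{energy}, \eqref{jets} and Lemma~\ref{low} now yield
\[
\frac1{(2\pi)^n}\int\kappa|G|^2\dd\xi=\int_A\Bc\Bc'V\dd x=\int_A\Bc(\Bc'q)\dd x=0 .
\]
Taking real parts, we see that $G$ vanishes on the open cone where $\re\kappa>0$. As $G$ is real analytic, it vanishes identically. By Lemma~\ref{bessel}, the set $A$ is an ellipsoid.\qed

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $u$ coincides almost everywhere on $A$ with a polynomial of degree at most $2m$. Put
\[
v=\big\langle(-\Delta)^{m-2}u,f\big\rangle,\qquad\kappa(\xi)=|\xi|^{2m-4}\big\langle P(\xi)^{-1}f,f\big\rangle ,
\]
where the inner product is linear in its first argument. With $z=P(\xi)^{-1}f\neq0$ we have
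\[
\re\langle P(\xi)^{-1}f,f\rangle=\re\langle z,P(\xi)z\rangle>0,
\]
so $\kappa$ satisfies \eqref{kappa}. Formula \eqref{Du} gives \eqref{v}. By Lemma~\ref{level}, the function $v$ coincides almost everywhere on $A$ with a polynomial of degree at most four. Theorem~\ref{multiplier} shows that $A$ is an ellipsoid.

Conversely, let $A$ be an open ellipsoid. The components of the symbols $\xi^\alpha P(\xi)^{-1}f$ in \eqref{Du} are smooth, even and homogeneous of degree zero. By Proposition~\ref{prop_ellipsoid}, the tensor $\nabla^{2m}u$ is constant in $A$. Hence $u$ is a polynomial of degree at most $2m$ in $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Let $u$ be a potential of $\Omega$ and put $F=\nabla^{2m}u$. By elliptic regularity, $F$ is continuous in $\Omega$. The function $t^{2m}u(x/t)-u(x)$ is a potential of the shell. It is a polynomial of degree at most $2m-1$ in $\Omega$ exactly when $F(x/t)=F(x)$ for all $x\in\Omega$. Since $t^{-1}\Omega\subset\Omega$, this identity can be iterated, and it gives $F(x)=\lim_{l\to\infty}F(t^{-l}x)=F(0)$. It is therefore equivalent to $F$ being constant in $\Omega$. As $\Omega$ is connected, Theorem~\ref{main} applies.

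(ii) By Lemma~\ref{level}, we have $P(D)w=f(1-\chi_A)$ in $\Rn$. Let $u$ be the potential of $A$ given by \eqref{V}. Then $h=w+u$ is tempered and $P(D)h=f$. Since $P(\xi)$ is invertible for $\xi\neq0$, the distribution $\wh h$ is supported at the origin, and $h$ is a polynomial. The bound on $w$ and Lemma~\ref{lem_V} give $\int_{|x|<R}|h|^2\dd x\leq CR^{n+4m}$ for $R\geq1$, so $h$ has degree at most $2m$. As $u=h$ almost everywhere on $A$, Theorem~\ref{main} applies again.
\end{proof}

\section{Uniform fields and polarization tensors}\label{sec_inclusions}

In this section we prove Theorem~\ref{inclusion}. Put
\[
P(\xi)=\langle a\,\xi^{\otimes m},\xi^{\otimes m}\rangle,\qquad\Gamma(\xi)\sigma=\frac{\sigma(\xi)}{P(\xi)}\,\xi^{\otimes m}\quad\text{for }\sigma\in S^m .
\]
The scalar symbol $P$ satisfies \eqref{elliptic}. The operator $\Gamma(\xi)$ on $S^m$ is symmetric and positive semidefinite. It is even and homogeneous of degree zero in $\xi$, and
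\begin{equation}\label{trace}
\tr\big(a\Gamma(\xi)\big)=1 .
\end{equation}

\subsection{An integral equation for the polarization}

A field $g\in L^2(\Rn;S^m)$ belongs to $\Gc^\perp$ exactly when $\langle\wh g(\xi),\xi^{\otimes m}\rangle=0$ for almost every $\xi$. Consequently, it belongs to $\Gc$ exactly when $\wh g(\xi)$ is a multiple of $\xi^{\otimes m}$ for almost every $\xi$. It follows that for $p\in L^2(\Rn;S^m)$ the conditions $g\in\Gc$ and $ag+p\in\Gc^\perp$ are together equivalent to $g=-\Gamma(D)p$. Since $c\,e_\tau-a\tau=a(e_\tau-\tau)+p_\tau$, problem \eqref{transmission} reads
\[
e_\tau=\tau-\Gamma(D)p_\tau .
\]
We extend elements of $L^2(\Omega;S^m)$ by zero and restrict this equation to $\Omega$. The result is
\begin{equation}\label{H}
Hp_\tau=\tau,\qquad\text{where}\quad Hp=(b-a)^{-1}p+(\Gamma(D)p)|_\Omega .
\end{equation}
The operator $H$ is bounded and self-adjoint on $L^2(\Omega;S^m)$. It is also injective. Indeed, if $Hp=0$, then $e=-\Gamma(D)p$ satisfies $p=(b-a)e\chi_\Omega$ and solves \eqref{transmission} with $\tau=0$. Hence $e=0$ and $p=0$.

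We identify $S^m$ with the space of constant fields in $L^2(\Omega;S^m)$. Let $u$ be a potential of $\Omega$ for $P(D)$. By \eqref{Du},
\begin{equation}\label{Gamma_u}
\big\langle\Gamma(D)(\sigma\chi_\Omega),\rho\big\rangle=\rho(D)\sigma(D)u\qquad\text{for }\sigma,\rho\in S^m .
\end{equation}

\begin{lemma}\label{invariant}
The operator $H$ maps $S^m$ into itself if and only if $\Omega$ is an ellipsoid.
\end{lemma}

\begin{proof}
The products $\rho(\xi)\sigma(\xi)$ span the forms of degree $2m$. By \eqref{Gamma_u}, we thus have $HS^m\subset S^m$ if and only if $\nabla^{2m}u$ is constant in $\Omega$. Since $\Omega$ is connected, the lemma follows from Theorem~\ref{main}.
\end{proof}

\subsection{Proof of Theorem~\ref{inclusion}}

(i) As $b-a$ is invertible, $e_\tau$ is constant in $\Omega$ if and only if $p_\tau\in S^m$. By \eqref{H} and the injectivity of $H$, this holds for all $\tau$ if and only if $S^m\subset HS^m$. These two spaces have the same finite dimension, so the inclusion is equivalent to $HS^m\subset S^m$. Now apply Lemma~\ref{invariant}.

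(ii) Here $H\geq(b-a)^{-1}>0$. Let $\Pi$ be the orthogonal projection onto $S^m$, which takes the mean over $\Omega$, and let $\Pi'=1-\Pi$. By \eqref{H} we have $\Pb=|\Omega|\,\Pi H^{-1}\Pi$ on $S^m$. The Schur complement formula gives
\[
|\Omega|\,\Pb^{-1}=\Pi H\Pi-Z,\qquad Z=\Pi H\Pi'\,(\Pi'H\Pi')^{-1}\,\Pi'H\Pi,
\]
where the inner inverse is taken on the range of $\Pi'$. The operator $Z$ is positive semidefinite, and it vanishes exactly when $\Pi'H\Pi=0$. By Plancherel's theorem,
\[
\Pi H\Pi=(b-a)^{-1}+\frac1{(2\pi)^n|\Omega|}\int\Gamma(\xi)|\wh\chi_\Omega(\xi)|^2\dd\xi .
\]
Multiplying by $a$, taking the trace and using \eqref{trace}, we obtain
\[
|\Omega|\tr(a\,\Pb^{-1})=\tr\big(a(b-a)^{-1}\big)+1-\tr(aZ).
\]
Since $a$ is positive definite, $\tr(aZ)\geq0$, with equality only for $Z=0$. This proves \eqref{HS}, and Lemma~\ref{invariant} settles the case of equality.

(iii) By \eqref{H}, the field $\Gamma(D)(\sigma\chi_\Omega)$ is equal in $\Omega$ to the constant $\tau-(b-a)^{-1}\sigma$. By \eqref{Gamma_u}, the function $\rho(D)\sigma(D)u$ is then constant in $\Omega$ for every form $\rho$ of degree $m$. Write $\sigma(\xi)=\sigma_1(\xi)\sigma_2(\xi)$ with real forms $\sigma_1$ and $\sigma_2$, where $\sigma_1\geq0$ has degree $d\geq4$. The number $d$ is even, and
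\[
Q(\xi)=|\xi|^{d-4}\sigma_2(\xi)\sigma(\xi)=|\xi|^{d-4}\sigma_1(\xi)\sigma_2(\xi)^2
\]
is a nonzero nonnegative form of degree $2m-4$. Thus $\kappa=Q/P$ satisfies \eqref{kappa}, and $v=Q(D)u$ satisfies \eqref{v} with $A=\Omega$. For $|\alpha|=4$ we have $D^\alpha v=\rho(D)\sigma(D)u$, where the form $\rho(\xi)=\xi^\alpha|\xi|^{d-4}\sigma_2(\xi)$ has degree $m$. The fourth derivatives of $v$ are therefore constant in the connected set $\Omega$. So $v$ is a polynomial of degree at most four there, and Theorem~\ref{multiplier} shows that $\Omega$ is an ellipsoid.\qed

\appendix

\section{Potentials of ellipsoids}\label{appendix}

The following fact underlies Eshelby's theorem \cite{Esh57}. We use the standard decomposition into plane waves.

\begin{proposition}\label{prop_ellipsoid}
Let $\mu\in C^\infty(\Rn\setminus\{0\})$ be even and homogeneous of degree zero, and let $E$ be an open ellipsoid. Then $\mu(D)\chi_E$ is constant in $E$.
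\end{proposition}

\begin{proof}
The class of such symbols is invariant under linear changes of variables, so we may assume that $E$ is the unit ball $B$. For $k\in\R$ and $\omega\in\Sn$ write $\wh\chi_B(k\omega)=F(k)$. The function $F$ is smooth, bounded and even. By \eqref{ball} it satisfies $X(X+n)F+k^2F=0$, where now $X=k\partial_k$. Hence the even function $h=|k|^{n-1}F$ satisfies
\[
(X-n+1)(X+1)h+k^2h=0
\]
in the sense of tempered distributions on $\R$. Define the even distribution $g$ by $\langle g,\psi\rangle=\int_\R h(k)\wh\psi(-k)\dd k$. By \eqref{euler} in dimension one,
\[
(s^2-1)g''+(n+1)s\,g'=0 .
\]
On $(-1,1)$ it follows that $g'=C(1-s^2)^{-(n+1)/2}$. Since $g'$ is odd, $C=0$, and $g$ is equal to a constant $g_0$ on this interval.

Let $\phi\in C_c^\infty(B)$. For each $\omega\in\Sn$, the function $\psi_\omega(s)=\int_{x\cdot\omega=s}\phi\dd S$ belongs to $C_c^\infty(-1,1)$, and $\wh\psi_\omega(k)=\wh\phi(k\omega)$. Using polar coordinates and the evenness of $\mu$, we find
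\[
\int\phi\,\mu(D)\chi_B\dd x=\frac1{2(2\pi)^n}\int_{\Sn}\mu(\omega)\langle g,\psi_\omega\rangle\dd\omega
=\frac{g_0}{2(2\pi)^n}\int_{\Sn}\mu\dd\omega\int\phi\dd x .
\]
Since $\phi$ is arbitrary, $\mu(D)\chi_B$ is constant in $B$.
\end{proof}

\end{document}
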